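\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\CCC}{\mathcal C}
\newcommand{\RRR}{\mathcal R}
\newcommand{\VVV}{\mathcal V}
\newcommand{\ZZZ}{\mathcal Z}
\newcommand{\vv}{\mathfrak v}
\newcommand{\OG}{\mathrm O}
\newcommand{\aut}{\mathit{Aut}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
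\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[$K3$ surfaces determined by their automorphism groups]
{The automorphism group determines all but finitely many singular $K3$ surfaces up to conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, with finitely many exceptions, the N\'eron--Severi lattice of a complex $K3$ surface of Picard number at least $13$ is determined by the commensurability class of its abstract automorphism group. The bound $13$ is sharp. In particular, all but finitely many singular $K3$ surfaces are determined by their automorphism groups up to Galois conjugation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a complex projective $K3$ surface with N\'eron--Severi lattice $S_X$, transcendental lattice $T_X$ and Picard number $\rho(X)$. When $\rho(X)=20$, the surface is called \emph{singular}. Shioda and Inose~\cite{SI} classified singular $K3$ surfaces by the oriented lattice $T_X$, and proved that their automorphism groups are infinite. Generators of these groups have been found for some surfaces of small discriminant, such as the three treated by Shimada~\cite{Sh}, who singles out the structure of the groups as an important problem.

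In this paper we classify these groups, apart from finitely many, up to isomorphism and up to commensurability. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. The main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $D_0$ with the following property. Let $X$ be a $K3$ surface with $\rho(X)\ge 13$ and $|\disc S_X|\ge D_0$, and let $Y$ be an arbitrary $K3$ surface. Then $\Aut(X)$ and $\Aut(Y)$ are commensurable if and only if $S_X$ and $S_Y$ are isometric.
\end{theorem}

The condition on the discriminant excludes finitely many lattices. For singular $K3$ surfaces we obtain a Torelli theorem whose only datum is an abstract finitely generated group.

\begin{corollary}\label{cor:singular}
For all but finitely many singular $K3$ surfaces $X$, the following conditions on a $K3$ surface $Y$ are equivalent:
\begin{itemize}
\item[(i)] $\Aut(Y)$ is isomorphic to $\Aut(X)$;
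\item[(ii)] $\Aut(Y)$ is commensurable with $\Aut(X)$;
\item[(iii)] $Y$ is singular, and $T_Y$ belongs to the genus of $T_X$;
\item[(iv)] $Y\cong X^\sigma$ for some automorphism $\sigma$ of the field $\C$.
\end{itemize}
\end{corollary}

The hypothesis on the Picard number cannot be weakened.

\begin{proposition}\label{prop:sharp}
For each $\rho$ with $1\le\rho\le 12$, there are pairs of $K3$ surfaces of Picard number $\rho$ and arbitrarily large discriminants whose automorphism groups are commensurable and whose N\'eron--Severi lattices are not isometric.
\end{proposition}

We deduce Theorem~\ref{thm:main} from a statement about lattices. Let $S$ be an even lattice of signature $(1,n)$. One sheet $\HH$ of $\{x\in S\otimes\R\mid x^2=1\}$ is a hyperbolic $n$-space, and $\OG^+(S)$ denotes the group of isometries of $S$ preserving it. A \emph{root} is a vector $r\in S$ with $r^2=-2$, and its \emph{mirror} is $r^\perp\cap\HH$. The reflections in the mirrors generate the Weyl group $W$. If $N$ is a closed chamber of $W$ and $\aut(N)$ is its stabilizer, then
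\[
\OG^+(S)=W\rtimes\aut(N).
\]
For $S=S_X$ we take the nef chamber as $N$. Its walls correspond to the smooth rational curves on $X$. By the Torelli theorem~\cite{PS}, $\Aut(X)$ is commensurable with $\aut(N)$.

We call $S$ \emph{admissible} if $n\ge 12$ and the discriminant group $S^\vee/S$ can be generated by $\rank S-4$ elements.

\begin{theorem}\label{thm:lattice}
For each $n\ge12$ there is a constant $D_n$ with the following property. Let $S$ and $S'$ be admissible lattices of rank $n+1$ with chambers $N$ and $N'$, and suppose that $|\disc S|,|\disc S'|\ge D_n$. If $\aut(N)$ and $\aut(N')$ are commensurable, then $S\cong S'$.
\end{theorem}

\begin{remark}
We do not compute $D_0$, so the individual surfaces of~\cite{Sh} may be among the exceptions. We also do not assert that every isomorphism of the groups is induced by an isometry of the lattices.
\end{remark}

We now recall earlier work. In~\cite{V}, Vinberg determined the automorphism groups of the singular $K3$ surfaces of discriminant $3$ and $4$. The method of Borcherds~\cite{B}, used in~\cite{Sh}, treats further surfaces one at a time. In~\cite{K1} and~\cite{T}, Kikuta and Takatsu showed that $\Aut(X)$ acts on $\HH$ as a geometrically finite group. In~\cite{FOY}, Fujiwara, Oguiso and Yu listed the lattices $S_X$ of rank at least $6$ for which $\Aut(X)$ is non-elementary hyperbolic.

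The closest result is due to Kikuta~\cite[Theorem D]{K2}. He considers surfaces with $\rho\ge4$ that contain smooth rational curves, any two of which have intersection number at least $3$. For these he proves that the automorphism groups are quasi-isometric exactly when there is a root-preserving rational isometry of the N\'eron--Severi lattices. His hypothesis forces $\rho\in\{4,5\}$. It makes the walls of $N$ disjoint, so that the rigidity of Schottky sets~\cite{BKM} applies. In our range the walls intersect, and $\Aut(X)$ has infinite covolume, so neither that theorem nor Mostow rigidity is available.

Our proof rests on the fact that the walls are sparse when the discriminant is large. An isomorphism of groups gives a barycenter map in the sense of Besson, Courtois and Gallot~\cite{BCG}. We show that this map covers almost all of the target chamber, although it need not respect the walls. It is therefore almost an isometry at most points, with an error bounded by a negative power of the discriminant. It then carries most roots close to roots, and the error is so small that their intersection numbers, being integers, are preserved. The barycenter method was applied to convex cores by Storm~\cite{St}, and almost-equality in it was studied for closed manifolds by Song~\cite{So}.

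The paper is arranged as follows. Section~\ref{sec:tools} collects tools on lattices and on hyperbolic space. In Section~\ref{sec:boundary}, we study the boundary of $N$. In Section~\ref{sec:bary}, we construct the almost isometry, and in Section~\ref{sec:roots}, we use it to match roots. In Section~\ref{sec:proof}, we prove Theorems~\ref{thm:main} and~\ref{thm:lattice} and Corollary~\ref{cor:singular}. Section~\ref{sec:examples} contains the examples for Proposition~\ref{prop:sharp}.

\medskip
{\bf Conventions.}
All $K3$ surfaces are complex and projective. Unless we say otherwise, $S$ is an admissible lattice of fixed rank $n+1$, and
\[
D:=|\disc S|,\qquad \eta:=D^{-1/2},
\]
where $D$ is sufficiently large in terms of $n$. Constants, including those in $\ll$ and $O(\cdot)$, depend only on $n$. We write $a\lesssim b$ if $a\le C_\beta D^\beta b$ for every $\beta>0$. The divisor function $\tau$ satisfies $\tau(D)\lesssim1$.

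For functions and subsets of $\HH$ invariant under a subgroup $\Lambda$ of finite index in $\OG^+(S)$, the symbols $\EE$ and $\PP$ denote mean and probability for the normalized volume on $\HH/\Lambda$. Given $x$, we let $x^+$ be a uniformly random point at distance $1$ from $x$. The distribution of the pair $(x,x^+)$ modulo $\Lambda$ is symmetric.

\section{Tools}\label{sec:tools}

\subsection{Lattices}
Each $x\in\HH$ defines a Euclidean norm on $S\otimes\R$ by
\[
|v|_x^2:=2(x\cdot v)^2-v^2=(x\cdot v)^2+|v_\perp|^2,
\]
where $v_\perp$ is the component of $v$ orthogonal to $x$. Let $\|\cdot\|_x$ be the corresponding operator norm. We have $|v\cdot w|\le|v|_x|w|_x$ and $|v|_y\le e^{d(x,y)}|v|_x$. We put
\[
m(x):=\min\{\,|v|_x \mid 0\ne v\in S\,\}.
\]

For a non-zero submodule $V\subset S$, let $\cov_x(V)$ be its covolume in $V\otimes\R$ with respect to $|\cdot|_x$. If $V$ is non-degenerate, we put $Z(V):=V^\perp\cap\HH$ when $V$ is negative definite, and $Z(V):=(V\otimes\R)\cap\HH$ otherwise. If $V$ is degenerate, its radical is generated by one isotropic vector $e$. The formula for the determinant of a rank one perturbation gives, in the two cases,
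\begin{equation}\label{eq:cov}
\cov_x(V)^2=
\begin{cases}
|\disc V|\,\cosh\bigl(2d(x,Z(V))\bigr),\\
2\,|\disc (V/\Z e)|\,(x\cdot e)^2.
\end{cases}
\end{equation}
Hence $\log\cov_x(V)$ is $1$-Lipschitz in $x$. Its non-empty sublevel sets are closed neighborhoods of $Z(V)$ or horoballs, and so they are convex.

Let $\RRR$ be the set of roots $r$ with $r\cdot S=\Z$, that is, with $r\notin 2S^\vee$.

\begin{lemma}\label{lem:generate}
The $\OG^+(S)$-orbit of any $r\in\RRR$ generates $S$.
\end{lemma}

\begin{proof}
By~\cite[Corollary 1.13.5]{N}, we have $S=\langle e,f\rangle\oplus S_0$ with $e^2=f^2=0$ and $e\cdot f=1$. The Gram matrix of $S_0$ is non-zero modulo every prime, so the products $w\cdot w'$ in $S_0$ generate $\Z$. The roots
\[
r_w:=f+w-(1+w^2/2)e\qquad(w\in S_0)
\]
are permuted transitively by the Eichler transformations fixing $e$. They generate $S$, because $r_{w+w'}-r_w-r_{w'}+r_0=-(w\cdot w')e$.

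Let $L$ be generated by the orbit of $r$. The ideal $r_w\cdot L$ is independent of $w$, so it contains $r\cdot S=\Z$. Reflecting in $r_w$ a vector $v\in L$ with $v\cdot r_w=1$, we obtain $r_w\in L$.
\end{proof}

\subsection{Siegel's formula}
Let $L$ be an even lattice of signature $(1,l)$ with $l\ge4$ that is unique in its genus. The Siegel--Weil formula~\cite{W} states that, for even $j$ and $T>0$, the mean over the hyperbolic space of $L$ of
\begin{equation}\label{eq:count}
\#\{\,v\in L\setminus\{0\}\mid v^2=j,\ |v_\perp|\le T\,\}
\end{equation}
is equal to
\begin{equation}\label{eq:siegel}
\frac{c_l\prod_p\delta_p(j)}{|\disc L|^{1/2}}\int_{u\in\R^l,\ -j<|u|^2\le T^2}\frac{du}{\sqrt{|u|^2+j}}.
\end{equation}
Here $c_l>0$ depends only on $l$, and
\[
\delta_p(j):=\lim_{k\to\infty}p^{-kl}\,\#\{\,v\in L/p^kL\mid v^2/2\equiv j/2 \bmod p^k\,\}.
\]
The formula remains valid if the condition $v\notin 2L^\vee$ is imposed both in~\eqref{eq:count} and in $\delta_2$.

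\begin{lemma}\label{lem:siegel}
Let $L$ be an even lattice of signature $(1,l)$ with $l\ge 11$, whose Gram matrix has rank at least $2$ modulo every prime. Put $\Delta:=|\disc L|$. Then the mean of~\eqref{eq:count} is
\[
\ll \tau(\Delta)\,\Delta^{-1/2}\,T^l/\sqrt{T^2+|j|}.
\]
\end{lemma}

\begin{proof}
The lattice is unique in its genus by~\cite[Corollary 1.13.3]{N}. In polar coordinates, the integral in~\eqref{eq:siegel} is $\ll T^l/\sqrt{T^2+|j|}$.

Let $b$ be the rank of the Gram matrix modulo $p$, and let $a:=\operatorname{ord}_p\Delta$. The mean over $L/p^kL$ of $\exp(2\pi i\,cv^2/2p^k)$, for $c$ prime to $p$, has modulus at most $p^{-kb/2}$ and at most $p^{(a-k(l+1))/2}$. Expanding $\delta_p$ in these Gauss sums, we get
\begin{equation}\label{eq:gauss}
|\delta_p(j)-1|\le\sum_{k\ge1}(p^k-p^{k-1})\min\bigl(p^{-kb/2},\,p^{(a-k(l+1))/2}\bigr).
\end{equation}
Since $b\ge2$, we have $\delta_p(j)\le 1+a+O(p^{-4})$. Thus $\prod_p\delta_p(j)\ll\tau(\Delta)$.
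\end{proof}

Summing over $|j|\le T^2$, we obtain, for $T\ge1$,
\begin{equation}\label{eq:short}
\PP(m(x)\le T)\ \le\ \EE\,\#\{\,0\ne v\in S\mid |v|_x\le T\,\}\ \lesssim\ \eta\,T^{n+1}.
\end{equation}

\subsection{Three expansion properties}

\begin{lemma}\label{lem:drift}
Let $Z\subset\HH$ be non-empty, closed and convex, let $p\in\HH$, and let $\Sigma$ be either $\HH$ or a hyperplane through $p$. The mean of $d(\cdot,Z)-d(p,Z)$ over the unit sphere about $p$ in $\Sigma$ is non-negative. It is at least a constant $c>0$ if $d(p,Z)\ge1$, and also if $\Sigma=\HH$ and $p$ is not an interior point of $Z$.
\end{lemma}

\begin{proof}
The function $d(\cdot,Z)$ is convex, which gives the first assertion. For the second, we may enlarge $Z$ to a half-space at the same distance from $p$. If $d(p,Z)>0$, the distance to this half-space is strictly convex in the directions tangent to its level set at $p$, and $\Sigma$ contains such a direction. So the mean is positive. It is also positive if $d(p,Z)=0$ and $\Sigma=\HH$, and in the limit $d(p,Z)\to\infty$, where we get a Busemann function. Compactness gives $c$.
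\end{proof}

The next lemma is an instance of the mass transport principle.

\begin{lemma}\label{lem:label}
Let $\Lambda\subset\OG^+(S)$ have finite index, and let $U\subset\HH$ be measurable and $\Lambda$-invariant. Suppose that each $x\in U$ is assigned, measurably and equivariantly, a non-empty finite family $\ZZZ(x)$ of non-empty closed convex sets, none of which has $x$ as an interior point. Then
\[
\PP(U)\ll\PP\bigl(x\in U,\text{ and either }x^+\notin U\text{ or }\ZZZ(x^+)\ne\ZZZ(x)\bigr).
\]
\end{lemma}

\begin{proof}
For $x\in U$, let $a(x,x^+)$ be the average of $d(x^+,Z)-d(x,Z)$ over $Z\in\ZZZ(x)$. Then $|a|\le1$, and the integral of $a$ is at least $c\,\PP(U)$ by Lemma~\ref{lem:drift}. On the set of pairs in $U$ with $\ZZZ(x)=\ZZZ(x^+)$, the function $a$ is antisymmetric and has integral $0$.
\end{proof}

Finally, by Burger and Sarnak~\cite{BS}, the non-zero Laplace spectrum of the quotient of $\HH$ by any congruence subgroup of $\OG^+(S)$ lies in $[(2n-3)/4,\infty)$. On this part of the spectrum, the operator of averaging over unit spheres is bounded above by a constant less than $1$. Therefore
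\begin{equation}\label{eq:gap}
\EE\,|f-\EE f|^2\ll\EE\,|f(x)-f(x^+)|^2
\end{equation}
for every bounded function $f$ invariant under a congruence subgroup.

\section{The boundary of the nef chamber}\label{sec:boundary}

For each primitive isotropic vector $e\in S$ that is positive on $\HH$, we put
\[
B_e:=\{\,x\in\HH\mid x\cdot e<1/2\,\},\qquad\text{and}\qquad Q:=N\setminus\textstyle\bigcup_eB_e.
\]
Let $G\subset\aut(N)$ be a torsion-free subgroup of finite index. We put $\Lambda:=W\rtimes G$ and $\vv:=\vol(N/G)=\vol(\HH/\Lambda)$.

\begin{lemma}\label{lem:Q}
The space $Q$ is a contractible $n$-manifold with non-empty boundary, $Q/G$ is compact, and $\operatorname{area}(\partial Q/G)\lesssim\eta\vv$.
\end{lemma}

\begin{proof}
The horoballs $B_e$ have disjoint closures, since $e\cdot e'\le2(x\cdot e)(x\cdot e')$. If the mirror of $r$ meets $\overline{B}_e$ at $x$, then $|e\cdot r|\le\sqrt2\,(x\cdot e)<1$, so $e\cdot r=0$. Hence $N\cap\overline B_e$ is a union of geodesic rays from $\partial B_e$ to $e$. It follows that $Q$ is a manifold with boundary and a deformation retract of the convex set $N$. The boundary is non-empty because $S$ is isotropic, and $Q/G$ is compact by reduction theory.

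A mirror or horosphere $\partial B_e$ meeting the ball $B(x,1)$ has bounded area in it and comes from a vector $v$ with $|v|_x\le4$. Averaging over $x$ and using~\eqref{eq:short}, we get the area bound.
\end{proof}

A connected component of $\partial Q$ may consist of infinitely many walls. We show that short vectors exist throughout its convex hull. The use of covolumes follows the reduction theory of Grayson~\cite{G}. Let $\VVV$ be the set of non-zero primitive submodules $V\ne S$ that are spanned over $\Q$ by roots and isotropic vectors.

\begin{proposition}\label{prop:hull}
One can attach to each component $K$ of $\partial Q$, equivariantly under $\aut(N)$, a closed convex set $Z_K\supset K$ such that every $x\in Z_K$ satisfies $\cov_x(V)\ll1$ for some $V\in\VVV$.
\end{proposition}

\begin{proof}
Let $R$ be a large absolute constant, fixed below. Put $b_1:=2$ and $b_{k+1}:=e^Rb_k^2$. We may assume that $D^{1/2}>b_{n+1}$. We put
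\[
C(V):=\{\,x\mid\cov_x(V)\le b_{\rank V}\,\},\qquad \CCC:=\textstyle\bigcup_{V\in\VVV}C(V).
\]
Then $\CCC$ contains $\partial Q$. We claim that if $y\in C(V_1)$, $z\in C(V_2)$ and $d(y,z)\le R$, then the segment $[y,z]$ lies within distance $1$ of $\CCC$.

Suppose first that $V_1\cap V_2$ contains an isotropic vector, or that one of $V_1,V_2$ contains the other. Then $C(V_1)$ and $C(V_2)$ have a common point in $\HH$ or at infinity. Indeed, a common isotropic vector is such a point by~\eqref{eq:cov}. If $V_1\subset V_2$ and $V_1$ is non-degenerate, then $Z(V_1)$ meets $Z(V_2)$ or, when $V_2$ is degenerate, is asymptotic to its radical. The claim follows, since both sets are convex and hyperbolic triangles are $1$-thin.

In the remaining case, the primitive closure $V$ of $V_1+V_2$ has rank $k$ greater than both ranks. The module $V_1\cap V_2$ is zero or non-degenerate, so its covolume is at least $1$. For $x\in[y,z]$ we obtain
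\[
\cov_x(V)\le\frac{\cov_x(V_1)\cov_x(V_2)}{\cov_x(V_1\cap V_2)}\le e^Rb_{k-1}^2=b_k.
\]
As $\cov_x(S)=D^{1/2}$, we have $V\ne S$. Thus $V\in\VVV$ and $[y,z]\subset C(V)$, and the claim is proved.

Call two points of $\CCC$ equivalent if they are joined by a sequence in $\CCC$ with steps of length at most $3$. Let $(y_i)$ be such a sequence with the least number of terms. For $|i-j|\le R/3$, the claim gives
\[
|i-j|-1\le d(y_i,y_j)\le3|i-j|.
\]
If $R$ is large enough, the local-to-global principle~\cite[Chapitre 3]{CDP} shows that $(y_i)$ is a quasi-geodesic with absolute constants. So the segment between two equivalent points stays within bounded distance of $\CCC$. A geodesic simplex lies within bounded distance of its edges, so the same holds for the closed convex hull of an equivalence class. We let $Z_K$ be the hull of the class containing $K$.
\end{proof}

By Minkowski's theorem there is a constant $B\ge1$ such that the \emph{thin part}
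\[
\Theta:=\{\,x\in\HH\mid m(x)\le B\,\}
\]
contains all $Z_K$, together with the $5$-neighborhoods of all mirrors and all $B_e$. By~\eqref{eq:short}, we have $\PP(\Theta)\lesssim\eta$.

\begin{corollary}\label{cor:cd}
The cohomological dimension of $G$ is $n-1$.
\end{corollary}

\begin{proof}
It is at most $n-1$ by Lemma~\ref{lem:Q}. Suppose that $\partial Q$ has a single component $K$. Apply Lemma~\ref{lem:label} to $U=\HH\setminus\Theta$, with $\ZZZ(wx)=\{wZ_K\}$ for $x\in N$ and $w\in W$. We get $1-\PP(\Theta)\ll\PP(\Theta)$, which is false for large $D$. Hence $H^{n-1}(G;\F_2G)=H^{n-1}_c(Q;\F_2)\cong\widetilde H_0(\partial Q;\F_2)$ is non-zero.
\end{proof}

\section{Application of the barycenter method}\label{sec:bary}

Let $S'$ be a second admissible lattice of rank $n+1$, with $D'\ge D$. Primes indicate objects attached to $S'$. The upper bounds of the form $\lesssim$ proved above hold for $S'$ with the same $\eta=D^{-1/2}$. Until the end of the proof of Theorem~\ref{thm:lattice}, we fix an isomorphism
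\[
\varphi\colon G\to G'
\]
between torsion-free subgroups of finite index in $\aut(N)$ and $\aut(N')$.

\subsection{The barycenter map}
We use a version of the map of~\cite{BCG}. Fix $o\in\HH$ and $o'\in\HH'$, and put $s:=n-1+\eta$. Let $\nu_x$ be the probability measure on $G$ proportional to $(x\cdot\gamma o)^{-s}$. It exists because $s>n-1$. Consider the function
\begin{equation}\label{eq:potential}
y\mapsto\int\log\frac{y\cdot\varphi(\gamma)o'}{o'\cdot\varphi(\gamma)o'}\,d\nu_x(\gamma)
\end{equation}
on $\HH'$. The gradient $u'$ of the integrand has length less than $1$, and its Hessian is $I-u'\otimes u'$. So~\eqref{eq:potential} is strictly convex, and it is proper by dominated convergence. Let $F(x)$ be its minimum point. The map $F\colon\HH\to\HH'$ is smooth and $\varphi$-equivariant.

Let $u=u_\gamma$ be the gradient of $\log(x\cdot\gamma o)$ at $x$, and evaluate $u'=u'_\gamma$ at $F(x)$. Let $H$, $H'$ and $C$ be the $\nu_x$-means of $u\otimes u$, $u'\otimes u'$ and $u'\otimes u$. The traces of $H$ and $H'$ are less than $1$. By the Cauchy--Schwarz inequality, $C=H'^{1/2}PH^{1/2}$ with $\|P\|\le1$. Differentiating $\int u'\,d\nu_x=0$, we get
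\begin{equation}\label{eq:dF}
dF=s\,(I-H')^{-1}H'^{1/2}PH^{1/2}.
\end{equation}
Let $\mu_i$ be the eigenvalues of $H'$. By~\cite[Appendice B]{BCG} and monotonicity, for $0\le\mu_i<1$ with $\sum\mu_i\le1$ we have
\begin{equation}\label{eq:BCG}
\prod_{i=1}^n\frac{\sqrt{\mu_i}}{1-\mu_i}\le\Bigl(\frac{\sqrt n}{n-1}\Bigr)^n,
\end{equation}
with equality only when all $\mu_i$ equal $1/n$. Since $\det H\le n^{-n}$, we can write
\[
|\Jac F(x)|=(1-\delta(x))\Bigl(\frac s{n-1}\Bigr)^n\qquad\text{with}\quad 0\le\delta(x)\le1.
\]
If one $\mu_i$ equals $1-a>1/2$, then the others are at most $a$. Hence any product of $n-1$ of the factors in~\eqref{eq:BCG} is bounded, and the full product tends to $0$ as $a\to0$. In particular, $F$ increases $(n-1)$-dimensional areas by at most a constant factor. By Lemma~\ref{lem:Q},
\begin{equation}\label{eq:area}
\operatorname{area}(F(\partial Q)/G')\lesssim\eta\vv.
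\end{equation}

When $\delta(x)<1$, the map $C$ is invertible. We then let $g_x\colon\HH\to\HH'$ be the isometry that sends $x$ to $F(x)$ and whose differential at $x$ is the orthogonal factor in the polar decomposition of $C$. We also regard $g_x$ as a linear isometry $S\otimes\R\to S'\otimes\R$. It satisfies $g_{\gamma x}=\varphi(\gamma)g_x\gamma^{-1}$ for $\gamma\in G$.

\begin{lemma}\label{lem:local}
There are constants $c_0,\delta_0\in(0,1/2)$ such that, if $d(x,y)\le c_0$ and $\delta(x),\delta(y)\le\delta_0$, then
\[
d(F(x),F(y))\le1\qquad\text{and}\qquad\|g_x^{-1}g_y-1\|_x\ll\sqrt{\delta(x)}+\sqrt{\delta(y)}.
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(x)$. Each of $|\det P|$, $\det H^{1/2}$ and the product~\eqref{eq:BCG} is at least $1-\delta$ times its upper bound. By compactness, $H$ and $H'$ are close to $I/n$ if $\delta_0$ is small. The function $\frac12\log\mu-\log(1-\mu)$ has positive first derivative and negative second derivative at $1/n$. So $1-\sum\mu_i$ and $\sum(\mu_i-1/n)^2$ are $O(\delta)$, and therefore $|\det C|\ge(1-O(\delta))n^{-n}$. The sum of the singular values of $C$ is at least $n|\det C|^{1/n}$. Hence
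\begin{equation}\label{eq:fit}
\int|u'-dg_x(u)|^2\,d\nu_x\le2-2n|\det C|^{1/n}\ll\delta.
\end{equation}
As $u'$ has mean $0$, it follows that the covariance matrix of $u$ is at least $I/2n$.

We have $\nu_y/\nu_x=1+O(c_0)$. So the function~\eqref{eq:potential} for $\nu_y$ has gradient $O(c_0)$ at $F(x)$, and Hessian at least $I/2$ on $B(F(x),1/10)$. For small $c_0$, its minimum point $F(y)$ lies in this ball. In particular, $q:=g_x^{-1}g_y$ satisfies $\|q\|_x\ll1$.

Let $\kappa_x(p):=p/(x\cdot p)-x$ be the coordinate of $p$ in the Klein ball centered at $x$. Then $u=-\kappa_x(\gamma o)$ and $u'=-\kappa_{F(x)}(\varphi(\gamma)o')$. The Klein coordinates at $F(x)$ and at $F(y)$ differ by a uniformly bi-Lipschitz map. Comparing~\eqref{eq:fit} at $x$ and at $y$, we obtain
\[
\int|\kappa_x(q\gamma o)-\kappa_x(\gamma o)|^2\,d\nu_x\ll\delta(x)+\delta(y).
\]

It remains to see that the left side is $\gg\|q-1\|_x^2$. The probability measures on the closed unit ball with covariance at least $I/2n$ form a compact set. If the inequality failed, the support of one of them would be fixed pointwise by an isometry $q\ne1$, or by the flow of a non-zero element of $\mathfrak{so}(1,n)$. This support lies in no affine hyperplane, so it contains points represented by a basis $v_0,\dots,v_n$ with $v_i\cdot v_j>0$ for $i\ne j$. These are eigenvectors. In the first case the eigenvalues are positive with $\lambda_i\lambda_j=1$ for $i\neq j$, and in the second they satisfy $\lambda_i+\lambda_j=0$. So they are all $1$, respectively all $0$, which is a contradiction.
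\end{proof}

\subsection{The image of the barycenter map}
Let $\pi_0$ and $\pi_0'$ be the sets of components of $\partial Q$ and $\partial Q'$. The isomorphism $\varphi$ is not assumed to match them. The following lemma is a substitute for such a matching.

\begin{lemma}\label{lem:homology}
For $y\in\operatorname{int}Q'\setminus F(\partial Q)$ there is a map $E_y$ from $\pi_0$ to the set of non-empty finite subsets of $\pi_0'$, with the following properties.
\begin{itemize}
\item[(a)] $E_y$ is locally constant in $y$, and $E_{\varphi(\gamma)y}(\gamma K)=\varphi(\gamma)E_y(K)$.
\item[(b)] If the degree $\deg(y)\in\F_2$ of $F|_Q$ at $y$ is $0$, then $E_y(K)$ does not depend on $K$.
\end{itemize}
\end{lemma}

\begin{proof}
We use coefficients in $\F_2$. Compose $F|_Q$ with the nearest point projection to $N'$ and with the retraction $N'\to Q'$. These send the complement of $\operatorname{int}Q'$ into $\partial Q'$, so preimages of points of $\operatorname{int}Q'$ are unchanged. Attach an outer collar to $Q'$ to obtain $\widehat Q'$. We get an equivariant map $f\colon Q\to\widehat Q'$ that misses $\partial\widehat Q'$. Both spaces are contractible with free cocompact actions, so $f$ is a proper homotopy equivalence.

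Each $K\in\pi_0$ is a locally finite $(n-1)$-cycle. For $a,b\in\widehat Q'\setminus f(\partial Q)$, choose a path from $a$ to $b$. Let $I(a,b)\in\F_2[\pi_0]$ be the finite sum whose coefficient at $K$ is the intersection number of this path with $f_*[K]$. It is independent of the path and locally constant in $a$ and $b$, and $I(a,b)+I(b,c)=I(a,c)$. Since $\sum_Kf_*[K]=\partial f_*[Q]$, the sum of its coefficients is $\deg(a)+\deg(b)$.

We may take a component $K'\in\pi_0'$ of $\partial\widehat Q'$ as an endpoint, and the degree there is $0$. We thus obtain a linear map
\[
J\colon\widetilde H_0(\partial\widehat Q')\to\widetilde H_0(\partial Q),\qquad K_1'+K_2'\mapsto I(K_1',K_2').
\]
Lefschetz duality gives $\widetilde H_0(\partial Q)\cong H_1(Q,\partial Q)\cong H_c^{n-1}(Q)$, and likewise for $\widehat Q'$. Under these isomorphisms $J$ is $f^*$. Hence $J$ is bijective. We put
\[
E_y(K):=K'+J^{-1}\bigl(\deg(y)K+I(K',y)\bigr)\in\F_2[\pi_0'].
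\]
The argument of $J^{-1}$ has coefficient sum $0$, so this is defined. It does not depend on $K'$, by the definition of $J$. Its coefficient sum is $1$, so it is a non-empty finite subset of $\pi_0'$. Properties (a) and (b) follow from the formula.
\end{proof}

\begin{proposition}\label{prop:cover}
We have $|\vv'/\vv-1|\lesssim\eta$ and $\int_{N/G}\delta\lesssim\eta\vv$. Moreover, for every measurable $G'$-invariant set $Y\subset N'$,
\begin{equation}\label{eq:pullback}
\vol\bigl(\{\,x\in N\mid F(x)\notin Y\,\}/G\bigr)\lesssim\eta\vv+\vol\bigl((N'\setminus Y)/G'\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $U$ be the set of $y\in N'\setminus(\Theta'\cup F(\partial Q))$ with $\deg(y)=0$. Assign to $y\in U$ the family of the sets $Z_{K'}$ with $K'\in E_y(K)$, and extend $U$ and this assignment by $W'$. None of these sets contains $y$. If a unit step from $y\in U$ leaves $U$ or changes the family, then it ends in $\Theta'$ or meets $F(\partial Q)$. By Crofton's formula and~\eqref{eq:area}, such steps have measure $\lesssim\eta(\vv+\vv')$ modulo $G'$. Lemma~\ref{lem:label} gives $\vol(U/G')\lesssim\eta(\vv+\vv')$.

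Points of degree $1$ lie in $F(Q)$. So $F(Q)$ covers $N'/G'$ except for a set of volume $\lesssim\eta(\vv+\vv')$. On the other hand, the volume it covers is at most
\[
\int_{Q/G}|\Jac F|\le(1+O(\eta))\int_{N/G}(1-\delta).
\]
Thus $\vv'-\vv\lesssim\eta(\vv+\vv')$. The same argument applies to $\varphi^{-1}$, and the first two assertions follow.

The integral of $|\Jac F|$ over $(Q\cap F^{-1}(Y))/G$ is at least the volume of $(Y\cap F(Q))/G'$. So its integral over the rest of $N/G$ is bounded by the right side of~\eqref{eq:pullback}. Finally, $|\Jac F|\ge1/2$ outside a subset of $N/G$ of volume $\lesssim\eta\vv$.
\end{proof}

Fix a constant $\alpha\in(0,1/2)$ such that two balls of radius $2$ with centers at distance at most $1$ share more than the fraction $2\alpha$ of their volume. We call $y\in N'\setminus\Theta'$ \emph{stable} if $y_1\mapsto E_{y_1}$ takes a single value $\widehat E_y$ on all but the fraction $\alpha$ of $B(y,2)$. Stable points at distance at most $1$ have the same $\widehat E$. If $y\in N'\setminus\Theta'$ is not stable, then at least the fraction $\alpha$ of the segments with endpoints in $B(y,2)$ meet $F(\partial Q)$. By Crofton's formula and~\eqref{eq:area}, the points of $N'/G'$ that are not stable have volume $\lesssim\eta\vv$.

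We call $x\in N$ \emph{good} if $x\notin\Theta$, $\delta(x)\le\delta_0$, and $F(x)$ is stable. We put $\theta(x):=\sqrt{\delta(x)}$ if $x$ is good, and $\theta(x):=1$ otherwise. From now on we keep $F$ only on $N$, and we extend our data to the other chambers by
\[
\theta(wx):=\theta(x),\qquad F(wx):=F(x),\qquad g_{wx}:=g_xw^{-1}\qquad(w\in W).
\]
They are equivariant for the homomorphism $\Lambda\to G\to G'$. Proposition~\ref{prop:cover} gives
\begin{equation}\label{eq:theta}
\EE\,\theta^2\lesssim\eta.
\end{equation}

A \emph{chain} is a sequence $x_0,\dots,x_b$ in $\HH$ with steps of length at most $c_0$. Its \emph{weight} is $\sum\theta(x_i)$.

\begin{lemma}\label{lem:chain}
A chain of weight $\lambda<1$ lies in a single chamber, and $\widehat E_{F(x_i)}$ is constant along it. If $p\in\HH$ and $\lambda\max_ie^{d(x_i,p)}\le1$, then
\[
\|g_{x_0}^{-1}g_{x_b}-1\|_p\ll\lambda\max_ie^{d(x_i,p)}.
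\]
\end{lemma}

\begin{proof}
All $x_i$ are good, so the first assertion follows from the definition of $\Theta$ and Lemma~\ref{lem:local}. For an isometry $q$ and $z\in\HH$, we have
\[
d(qz,z)\le\sqrt{-(qz-z)^2}\le|qz-z|_x\ll\|q-1\|_x\,e^{d(x,z)}.
\]
By Lemma~\ref{lem:local} and the triangle inequality, $d(g_{x_0}z,g_{x_b}z)\ll\lambda\max_ie^{d(x_i,p)}$ for all $z\in B(p,1)$. This bounds the operator norm at $p$.
\end{proof}

\section{Recovering the smooth rational curves}\label{sec:roots}

The estimate~\eqref{eq:theta} says nothing near the mirrors, whose neighborhoods have measure about $\eta$. We therefore look at each mirror from the distance $t$ at which a typical point sees about one mirror. We put
\[
A:=e^t:=\eta^{-1/(n-1)}\le\eta^{-1/11},\qquad \sigma:=A^2\eta^{2/5}.
\]
The inequality that makes the proof work is
\begin{equation}\label{eq:room}
A^2\sigma\le\eta^{2/55}.
\end{equation}

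For a root $r$, let $h(y,r)$ be the signed distance from $y$ to its mirror, so that $y\cdot r=\sqrt2\sinh h(y,r)$. We put
\[
\Omega:=\{\,(r,y)\in\RRR\times\HH\mid t\le h(y,r)\le t+1\,\},\qquad M(y):=\#\{\,r\mid(r,y)\in\Omega\,\}.
\]
We give $\Omega/\Lambda$ the probability measure proportional to the volume in $y$. For $\omega=(r,y)$, let $z$ be the foot of the perpendicular from $y$ to the mirror of $r$. For given $r$ and $h=h(y,r)$, the point $z$ is equidistributed on the mirror modulo the stabilizer of $r$.

\subsection{The distribution of mirrors}

\begin{lemma}\label{lem:moments}
{\rm(a)} We have $\tau(D)^{-1}\ll\EE M\ll\tau(D)$ and $\EE M^2\ll\tau(D)\,\EE M$.

{\rm(b)} Outside a subset of $\Omega/\Lambda$ of probability $\lesssim\eta$, no mirror other than that of $r$ meets $B(z,2)\cup[z,y]$, and no $\overline B_e$ meets $B(z,2)$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:siegel} with $j=-2$ and the condition $r\notin2S^\vee$. We have $|r_\perp|=\sqrt2\cosh h$, so the relevant integral has order $A^{n-1}=\eta^{-1}$. Thus $\EE M$ has the order of $\prod_p\delta_p$, which is $\ll\tau(D)$. The Gram matrix of $S$ has rank at least $4$ modulo every prime. For odd $p$, \eqref{eq:gauss} therefore gives $\delta_p\ge1-1/p$, and $\delta_p=1+O(p^{-4})$ if $p\nmid D$. Modulo $2$, the form $v^2/2$ takes the value $1$ on a non-degenerate plane, so $\delta_2\ge2^{-n}$ by Hensel's lemma. This proves the bounds on $\EE M$.

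Let $S_r$ be the orthogonal complement of $r\in\RRR$ in $S$. Its hyperbolic space is the mirror of $r$, and $|\disc S_r|=2D$. Its Gram matrix has rank at least $2$ modulo every prime, so Lemma~\ref{lem:siegel} applies with $l=n-1$. A root $r_1\ne\pm r$ is determined by
\[
a:=r\cdot r_1\qquad\text{and}\qquad w:=2r_1+ar\in S_r\setminus\{0\}.
\]
Taking $w_\perp$ with respect to $z$, we have
\[
w^2=2a^2-8,\qquad|w_\perp|^2=(z\cdot w)^2-2a^2+8,
\]
\[
2\,z\cdot r_1=z\cdot w,\qquad 2\,y\cdot r_1=(z\cdot w-\sqrt2\,a\tanh h)\cosh h.
\]

If $(r_1,y)\in\Omega$, then $z\cdot w=\sqrt2\,a\tanh h+O(1)$, and so
\[
|w_\perp|^2=-2a^2/\cosh^2h+O(1+|a|).
\]
Thus $|a|\ll A^2$ and $|w_\perp|^2\ll1+|a|$. By Lemma~\ref{lem:siegel}, the mean number of such $r_1$ is
\[
\ll\tau(D)\,\eta\sum_{|a|\ll A^2}(1+|a|)^{(n-3)/2}\ll\tau(D)\,\eta A^{n-1}=\tau(D).
\]
The mean of $M(y)$ over $\Omega/\Lambda$ equals $\EE M^2/\EE M$, so (a) follows.

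If the mirror of $r_1$ meets $[z,y]$, then $z\cdot w$ lies between $0$ and $\sqrt2\,a\tanh h$. Hence $|w_\perp|^2\le8$ and $|a|\ll A$. The mean number of such $r_1$ is $\lesssim\eta\sum_{|a|\ll A}(1+|a|)^{-1}\lesssim\eta$. Finally, if another mirror or a horoball meets $B(z,2)$, its defining vector $v$ gives the non-zero vector $2v+(v\cdot r)r\in S_r$ of bounded norm at $z$. This has probability $\lesssim\eta$ by Lemma~\ref{lem:siegel}.
\end{proof}

By (a) and the Cauchy--Schwarz inequality, every $\Lambda$-invariant function $f\ge0$ on $\HH$ satisfies
\begin{equation}\label{eq:palm}
\text{the mean of $f(y)$ over $\Omega/\Lambda$}\ =\ \EE(Mf)/\EE M\ \lesssim\ (\EE f^2)^{1/2}.
\end{equation}

\subsection{Roots correspond to roots}

\begin{proposition}\label{prop:match}
Outside a subset of $\Omega/\Lambda$ of probability $\lesssim\eta^{1/10}$, the point $y$ is good and there is a root $v\in S'$ with
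\begin{equation}\label{eq:match}
|g_y^{-1}v-r|_y\ll A\sigma.
\end{equation}
\end{proposition}

We fix the implied constant, and call $(r,y)$ \emph{matched} when this conclusion holds.

\begin{proof}
We call an event \emph{rare} if it has probability $\lesssim\eta^{1/10}$. Choose $\omega=(r,y)$ at random, and a uniformly random unit vector $\xi$ tangent to the mirror at $z$. Let $z_j$ $(j\in\R)$ be the geodesic with initial vector $\xi$. Let $y_j$ be the point at height $h(y,r)$ above $z_j$, and put $\omega_j:=(r,y_j)$. By the invariance of the Liouville measure, the distribution of $(\omega_j,\omega_{j+1})$ modulo $\Lambda$ is symmetric and independent of $j$.

Call $\omega$ \emph{clean} if $y$ is good and the conclusion of Lemma~\ref{lem:moments}(b) holds. For clean $\omega$, we put $p(\omega):=g_yz\in\HH'$. If moreover $y\in N$, then $z$ lies on a component $K$ of $\partial Q$, and we let $\ZZZ(\omega)$ be the family of the $Z_{K'}$ with $K'\in\widehat E_{F(y)}(K)$. We extend $\ZZZ$ to all clean $\omega$ by $W$-invariance.

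Put $b:=\lceil e^{t+1}/c_0\rceil$. The points $y_{i/b}$ $(0\le i\le b)$ form a chain. Its mean weight is $\lesssim A\eta^{1/2}$ by~\eqref{eq:theta} and~\eqref{eq:palm}. Call $(\omega_0,\omega_1)$ \emph{linked} if both are clean and this weight is at most $A\eta^{2/5}$. This is a symmetric condition, and its failure is rare. For a linked pair, Lemma~\ref{lem:chain} gives
\begin{equation}\label{eq:linked}
\|g_{y_0}^{-1}g_{y_1}-1\|_{z_0}\ll\sigma\qquad\text{and}\qquad\ZZZ(\omega_0)=\ZZZ(\omega_1).
\end{equation}
For the second assertion, note that if $y_0\in N$, then $y_1\in N$ and $[z_0,z_1]\subset\partial Q$.

\smallskip
\emph{Step 1. The point $p(\omega)$ is close to some $Z_{K'}$.}
For clean $\omega_0$, let $a$ be the average over $Z\in\ZZZ(\omega_0)$ of
\[
d(g_{y_0}z_1,Z)-d(g_{y_0}z_0,Z).
\]
Then $|a|\le1$. On linked pairs, \eqref{eq:linked} allows us to replace $g_{y_0}z_1$ by $p(\omega_1)$ with error $O(\sigma)$, and the resulting expression is antisymmetric. As $\sigma\le\eta^{1/5}$, the integral of $a$ over all pairs with $\omega_0$ clean is $\lesssim\eta^{1/10}$.

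As $\xi$ varies, $g_{y_0}z_1$ runs over the unit sphere about $p(\omega_0)$ in a hyperplane. By Lemma~\ref{lem:drift}, it is therefore rare that $p(\omega)$ has distance at least $1$ from every member of $\ZZZ(\omega)$. By Proposition~\ref{prop:hull}, outside a rare event,
\begin{equation}\label{eq:smallV}
\cov_{p(\omega)}(V)\ll1\qquad\text{for some }V\in\VVV'.
\end{equation}

\smallskip
\emph{Step 2. The module $V$ has rank one.}
By~\eqref{eq:short} for $S'$ and~\eqref{eq:pullback},
\[
\PP\bigl(m'(F(x))\le A^{3/5}\bigr)\lesssim\eta A^{3(n+1)/5}\le\eta^{16/55}.
\]
So by~\eqref{eq:palm}, outside a rare event,
\begin{equation}\label{eq:thick}
m'(F(y))>A^{3/5}.
\end{equation}
Call a clean $\omega$ \emph{typical} if it satisfies~\eqref{eq:smallV} and~\eqref{eq:thick}. Let $\omega$ be typical. By Minkowski's theorem, every submodule of $S'$ of rank at least $2$ has covolume $\gg A^{6/5}$ at $F(y)$. Since $d(F(y),p(\omega))\le t+1$, it has covolume $\gg A^{1/5}$ at $p(\omega)$. Hence $V=\Z v(\omega)$, where $v(\omega)$ is a root or a primitive isotropic vector with $|v(\omega)|_{p(\omega)}\ll1$.

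If $\omega_0$ and $\omega_1$ are typical and linked, then $v(\omega_0)$ and $v(\omega_1)$ both have bounded norm at $p(\omega_0)$. By the same covolume bound, they agree up to sign.

\smallskip
\emph{Step 3. The vector $v(\omega)$ is a root close to $\pm g_yr$.}
Put $\ell:=\lceil\log D\rceil$. Outside a rare event, the $\omega_j$ for integers $|j|\le\ell$ are all typical, and consecutive ones are linked. So, outside a rare set of $\omega$, this holds for at least half of the directions $\xi$. Fix such $\omega$ and $\xi$, and put $v:=v(\omega)$ and $u_j:=g_{y_j}^{-1}v$. By Step 2 and~\eqref{eq:linked},
\[
|u_j|_{z_j}\ll1,\qquad|u_{j+1}-u_j|_{z_j}\ll\sigma.
\]
The isotropic vector $z+\xi$ has norm $\sqrt2\,e^{-j}$ at $z_j$. Therefore
\[
|u_0\cdot(z+\xi)|\le|u_\ell\cdot(z+\xi)|+\sum_{j=0}^{\ell-1}|(u_{j+1}-u_j)\cdot(z+\xi)|\ll e^{-\ell}+\sigma\ll\sigma.
\]
Negative $j$ give the same bound for $z-\xi$. So $u_0\cdot z=O(\sigma)$, and $u_0\cdot\xi=O(\sigma)$ for at least half of the directions $\xi$. Consequently
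\[
u_0=cr+u,\qquad c\in\R,\quad u\cdot r=0,\quad|u|_z\ll\sigma,
\]
and $v^2=-2c^2+O(\sigma^2)$.

If $v$ were isotropic, then $c=O(\sigma)$ and $|v|_{F(y)}=|u_0|_y\ll A\sigma$, contrary to~\eqref{eq:room} and~\eqref{eq:thick}. Thus $v$ is a root. After changing its sign, we have $c=1+O(\sigma^2)$. Then $|u_0-r|_z\ll\sigma$, which implies~\eqref{eq:match}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:lattice} and Corollary~\ref{cor:singular}}\label{sec:proof}

We put
\[
\RRR_k(x):=\{\,r\in\RRR\mid|h(x,r)-t|\le k\,\}.
\]
These sets are $\OG^+(S)$-equivariant, and $\RRR_k(x^+)\subset\RRR_{k+1}(x)$. Let $\varepsilon>0$ be a small constant, to be chosen in terms of $n$. Implied constants in bounds of the form $O(\varepsilon)$ do not depend on $\varepsilon$.

\begin{lemma}\label{lem:span}
There is an integer $k=o(\log D)$ such that $\RRR_k(x)$ spans $S\otimes\Q$ with probability $1-O(\varepsilon)$.
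\end{lemma}

\begin{proof}
Let $p_k:=\PP(\RRR_k(x)\ne\emptyset)$. By Lemma~\ref{lem:moments},
\[
p_1\ge(\EE M)^2/\EE M^2\gg\tau(D)^{-2}.
\]
Applying~\eqref{eq:gap} to the indicator function of $\{\RRR_k(x)\ne\emptyset\}$, we get $p_{k+1}-p_k\gg p_k(1-p_k)$. So $p_{k_0}\ge1-\varepsilon$ for some $k_0\ll\log(\tau(D)/\varepsilon)$.

Let $V_k(x)$ be the primitive submodule of $S$ spanned over $\Q$ by $\RRR_k(x)$. It increases with $k$, and its rank is at most $n+1$. Hence there is $k$ with $k_0<k\le k_0+O(1/\varepsilon)$ such that $\PP(V_{k-1}(x)\ne V_{k+1}(x))\le\varepsilon$. For this $k$,
\[
\PP(V_k(x^+)\ne V_k(x))\le\varepsilon.
\]

Let $U$ be the set of $x\notin\Theta$ with $0\ne V_k(x)\ne S$. Assign to $x\in U$ the proper subspace $Z(V_k(x))$ if $V_k(x)$ is non-degenerate, and the horoball $\overline B_e$ if its radical is $\Z e$. Lemma~\ref{lem:label} gives $\PP(U)\ll\varepsilon+\PP(\Theta)\ll\varepsilon$.
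\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We may assume that $D\le D'$ and that we are in the setting of Section~\ref{sec:bary}. Fix $k$ as in Lemma~\ref{lem:span}. Note that $e^{O(k)}\lesssim1$.

\smallskip
\emph{Step 1. Rational isometries.}
Let $M^*(y)$ be the number of $r$ such that $(r,y)\in\Omega$ is not matched. By Proposition~\ref{prop:match} and Lemma~\ref{lem:moments}, $\EE M^*\lesssim\eta^{1/10}$. Call $x\in\HH$ \emph{regular} if $\RRR_k(x)$ spans $S\otimes\Q$ and
\[
\theta(x)\le\eta^{2/5},\qquad\int_{B(x,k+5)}\theta\le\eta^{2/5},\qquad\int_{B(x,k+5)}M^*\le\eta^{1/20}.
\]
By~\eqref{eq:theta} and Markov's inequality, $x$ is regular with probability $1-O(\varepsilon)$.

Let $x$ be regular, and let $y\in B(x,k+4)$ satisfy $\theta(y)\ll\eta^{2/5}$. Every ball of radius $c_0/3$ centered on $[x,y]$ contains a point with $\theta\ll\eta^{2/5}$. So $x$ and $y$ are joined by a chain of weight $\ll k\eta^{2/5}$ in $B(x,k+5)$. By Lemma~\ref{lem:chain},
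\begin{equation}\label{eq:near}
\|g_x^{-1}g_y-1\|_x\lesssim\eta^{2/5}.
\end{equation}

Now let $r\in\RRR_{k+1}(x)$, so that $|r|_x\lesssim A$. The points $y\in B(x,k+4)$ with $(r,y)\in\Omega$ include a ball of radius $1/2$. By regularity, this ball contains a point $y$ with $\theta(y)\ll\eta^{2/5}$ for which $(r,y)$ is matched. By~\eqref{eq:match} and~\eqref{eq:near}, there is a root $r'\in S'$ with
\begin{equation}\label{eq:rprime}
|g_x^{-1}r'-r|_x\lesssim A\sigma.
\end{equation}
It is unique, because the bound tends to $0$ and $m'(F(x))>1$.

For $r_1,r_2\in\RRR_{k+1}(x)$, we get from~\eqref{eq:room}
\[
|r_1'\cdot r_2'-r_1\cdot r_2|\lesssim A^2\sigma\le\eta^{2/55}.
\]
The left side is an integer, so it vanishes for large $D$. Since $\RRR_k(x)$ spans and $\rank S=\rank S'$, there is a unique isometry
\[
\psi_x\colon S\otimes\Q\to S'\otimes\Q
\]
with $\psi_x(r)=r'$ for all $r\in\RRR_{k+1}(x)$. If $x$ and $x^+$ are both regular, then $\psi_x$ and $\psi_{x^+}$ agree on $\RRR_k(x^+)$ by~\eqref{eq:near} and~\eqref{eq:rprime}, and hence are equal.

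We put $L_x:=\psi_x^{-1}(S')$. This is a lattice in $S\otimes\Q$ that is isometric to $S'$ and contains $\RRR_k(x)$. We have $L_{\lambda x}=\lambda L_x$ for $\lambda\in\Lambda$. With probability $1-O(\varepsilon)$, the lattices $L_x$ and $L_{x^+}$ are defined and equal.

\smallskip
\emph{Step 2. Integrality.}
Since $\Lambda$ need not be a congruence subgroup, we average over its cosets. For a lattice $L$ of full rank in $S\otimes\Q$, let $f(x,L)\ge0$ be the square root of the proportion of cosets $\Lambda\gamma\subset\OG^+(S)$ for which $\gamma x$ is regular and $L_{\gamma x}=\gamma L$. Then $f(\gamma x,\gamma L)=f(x,L)$ for all $\gamma\in\OG^+(S)$. If $f(x,L)\ne0$, then $L\cong S'$ and $L\supset\RRR_k(x)$. Step 1 and the inequality $(\sqrt a-\sqrt b)^2\le|a-b|$ give
\[
\EE\sum_Lf(x,L)^2=1-O(\varepsilon),\qquad\EE\sum_L|f(x,L)-f(x^+,L)|^2\ll\varepsilon.
\]

The stabilizer of each $L$ is a congruence subgroup, so~\eqref{eq:gap} applies to $f(\cdot,L)$. The function $f_0(L):=\EE f(\cdot,L)$ is constant on the $\OG^+(S)$-orbits, which are finite, and
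\[
\EE\sum_L|f(x,L)-f_0(L)|^2\ll\varepsilon,\qquad\sum_Lf_0(L)^2=1-O(\varepsilon).
\]
Choose $x$ with $\RRR_k(x)\ne\emptyset$ and $\sum_L|f(x,L)-f_0(L)|^2\ll\varepsilon$, and choose $r\in\RRR_k(x)$. Then
\begin{equation}\label{eq:miss}
\sum_{L\not\ni r}f_0(L)^2\ll\varepsilon.
\end{equation}

Suppose that a lattice $L$ does not contain $S$. Then $L\cap S$ lies in a sublattice of some prime index $p$ in $S$. By Lemma~\ref{lem:generate}, there are $n+1$ vectors in the orbit of $r$ that generate $S/pS$. Every lattice in the orbit of $L$ misses one of them. Each of these vectors is missed by as many lattices of the orbit as $r$ is. So at least the fraction $1/(n+1)$ of the orbit of $L$ misses $r$.

If this applied to every $L$ with $f_0(L)\ne0$, the sum in~\eqref{eq:miss} would be at least $(1-O(\varepsilon))/(n+1)$. For small $\varepsilon$ this is impossible. Hence some $L\cong S'$ contains $S$. Then $D=[L:S]^2D'$, and $D\le D'$ gives $S=L\cong S'$.
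\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The commensurability class of $\Aut(X)$ is that of $\aut(N)$, so it depends only on $S_X$. This proves one implication.

The group $S_X^\vee/S_X\cong T_X^\vee/T_X$ is generated by $22-\rho(X)$ elements. So $S_X$ is admissible when $\rho(X)\ge13$. Call an admissible lattice of rank at most $20$ \emph{large} if its discriminant is large enough for Theorem~\ref{thm:lattice} and Corollary~\ref{cor:cd}. Two large lattices with commensurable groups $\aut(N)$ have the same rank by Corollary~\ref{cor:cd}, and are therefore isometric.

Up to isometry, only finitely many admissible lattices of rank at most $20$ are not large. By what we have just shown, the group of each of them is commensurable with the group of at most one large lattice. Choose $D_0$ greater than the absolute discriminants of these finitely many lattices and of their large partners.

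Let $X$ be as in the theorem, and suppose that $\Aut(Y)$ is commensurable with $\Aut(X)$. Both groups have virtual cohomological dimension $\rho(X)-2\ge11$. That of $\Aut(Y)$ is at most $3$ if $\rho(Y)\le4$. If $\rho(Y)\ge5$, it is at most $\rho(Y)-2$, because the topological assertions of Lemma~\ref{lem:Q} need only that the lattice be isotropic. Thus $\rho(Y)\ge13$, and $S_Y$ is admissible. By the choice of $D_0$ it is large, and so $S_Y\cong S_X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
By~\cite{SI}, only finitely many singular $K3$ surfaces satisfy $|\disc S_X|<D_0$. We exclude them. The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are clear.

If (ii) holds, then $S_Y\cong S_X$ by Theorem~\ref{thm:main}. So $T_X$ and $T_Y$ have the same signature and discriminant form, and (iii) follows from~\cite[Corollary 1.9.4]{N}.

By a theorem of Sch\"utt~\cite[Section 5]{Sc}, first proved by Shimada for fundamental discriminants, the lattices $T_{X^\sigma}$ exhaust the genus of $T_X$. Complex conjugation reverses the orientation. So (iii) implies (iv) by~\cite{SI}.
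\end{proof}

\section{Examples}\label{sec:examples}

We prove Proposition~\ref{prop:sharp}. By~\cite[Theorem 1.12.4]{N}, an even lattice of signature $(a,b)$ embeds primitively in the indefinite even unimodular lattice of signature $(a',b')$ if $a\le a'$, $b\le b'$ and $2(a+b)\le a'+b'$. By the surjectivity of the period map, every primitive sublattice of the $K3$ lattice of signature $(1,\rho-1)$ is the N\'eron--Severi lattice of a $K3$ surface.

\subsection{Picard number at most $11$}
Let $L$ be an even lattice of signature $(1,\rho-1)$ with $\rho\le11$. For $m\ge2$, the rescaled lattices $L(m)$ are pairwise non-isometric N\'eron--Severi lattices. They have no roots, so $\aut(N)=\OG^+(L)$ for all of them.

\subsection{Picard number $12$}
Let $A_2$ and $E_8$ be the negative definite root lattices. Put $M_1:=E_8$ and $M_2:=\langle-1\rangle^{8}$. For $m\ge1$, consider the even lattices of signature $(1,11)$
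\[
S_i:=A_2\oplus\langle2\rangle\oplus M_i(8)\oplus\langle-16m\rangle\qquad(i=1,2).
\]
The lattice $A_2\oplus\langle2\rangle$ is the sum of a unimodular hyperbolic plane and $\langle-6\rangle$. The complement of this plane in $S_i$ is negative definite of rank $10$, so it embeds primitively in the even unimodular lattice of signature $(2,18)$. Hence $S_1$ and $S_2$ are N\'eron--Severi lattices.

They are not isometric. Indeed, $S_2\cap8S_2^\vee$ contains a vector of square $-8$, whereas all squares in $S_1\cap8S_1^\vee$ are divisible by $16$.

Let $(a,b)$ and $c$ be the coordinates of a root of $S_i$ in $A_2$ and in $\langle2\rangle$. Then
\[
a^2-ab+b^2\equiv1+c^2\pmod4.
\]
The left side is never $2$ modulo $4$, so $c$ is even. Thus all roots of $S_i$ lie in the sublattice
\[
A_2\oplus(\langle1\rangle\oplus M_i)(8)\oplus\langle-16m\rangle
\]
of index $2$. These two sublattices are isometric, since $\langle1\rangle\oplus M_1$ and $\langle1\rangle\oplus M_2$ are both odd unimodular of signature $(1,8)$. Identifying them, we realize $S_1$ and $S_2$ in one rational quadratic space, with the same roots and hence the same chambers. The group $\OG^+(S_1)\cap\OG^+(S_2)$ has finite index in both orthogonal groups. So the two stabilizers of a chamber are commensurable, and so are the automorphism groups of the corresponding $K3$ surfaces. Letting $m\to\infty$ completes the proof of Proposition~\ref{prop:sharp}.

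\end{document}
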